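\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}

\title{Finite generation of the homology of hyperelliptic Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $k$-th integral homology group of the hyperelliptic Torelli group of genus $g$ is finitely generated for $g\geq 8(k+1)^2$, and that its abelianization is finitely generated for $g \geq 9$. We prove the analogous result for the kernel of the Burau representation at $t=-1$.
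\end{abstract}

\maketitle

\section{Introduction}

Let $D_n$ be a disc with $n\geq 3$ marked points, $B_n$ its mapping class group and $P_n\leq B_n$ the pure braid group. Let $\Sigma_n\to D_n$ be the double cover branched over the marked points, and equip $\Lambda_n=H_1(\Sigma_n;\Z)$ with the intersection form $\omega$. Set $V_n=\Lambda_n$ if $n$ is odd and $V_n=\Lambda_{n+1}\supset\Lambda_n$ if $n$ is even, so that $V_n$ is unimodular. Lifting braids to the cover gives a representation
\[
\rho\colon B_n\to \Sp(V_n).
\]
Its kernel $\BI_n$ is also the kernel of the Burau representation at $t=-1$. For $x\in V_n$, we write $t_x$ for the transvection $v\mapsto v+\omega(x,v)x$.

This work concerns $\BI_n$ and the \emph{hyperelliptic Torelli group} $\SI_g$. The latter consists of the mapping classes of a closed surface of genus $g\geq2$ that commute with a fixed hyperelliptic involution and act trivially on homology. It is the fundamental group of each component of the branch locus of the period map, and there is a central extension (see \cite{BMP})
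\begin{equation}\label{eq:central}
1\to\Z\to\BI_{2g+1}\to\SI_g\to1.
\end{equation}

The group $\SI_2$ is free of infinite rank \cite{Mess}. Brendle--Childers--Margalit \cite{BCM} showed that $\SI_g$ has cohomological dimension $g-1$ and that $H_{g-1}(\SI_g)$ is not finitely generated. Brendle--Margalit--Putman \cite{BMP} found an infinite generating set, and Kordek--Margalit \cite{KM} gave a lower bound for the rank of $H_1(\SI_g)$. Whether the homology below the top degree is finitely generated has remained open, even for $H_1$ (see \cite{Hain,BCM,KM}). As far as we know, it had not been decided for any pair $(g,k)$ with $1\leq k\leq g-2$. Our goal is to answer this question in every degree $k$ once $g$ is large.

\begin{theorem}\label{thm:main}
Assume that $n\geq 16(k+1)^2$, or that $k=1$ and $n\geq18$. Then $H_k(\BI_n;\Z)$ is a finitely generated abelian group, and $t_x^{32}$ acts unipotently on it for every $x\in\Lambda_n$.
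\end{theorem}

\begin{corollary}\label{cor:closed}
$H_k(\SI_g;\Z)$ is finitely generated for $g\geq8(k+1)^2$, and $H_1(\SI_g;\Z)$ is finitely generated for $g\geq9$.
\end{corollary}

Theorem \ref{thm:main} also has consequences for the congruence subgroups $B_n[\ell]=\rho^{-1}(\Sp_{2g}(\Z)[\ell])$, where $n=2g+1$ and $\Sp_{2g}(\Z)[\ell]$ is the kernel of reduction modulo $\ell$.

\begin{corollary}\label{cor:level}
Let $n=2g+1$ with $g\geq8(k+1)^2$.
\begin{enumerate}
\item The action of $\Sp_{2g}(\Z)[32]$ on $H_k(\BI_n;\Q)$ extends to an algebraic representation of $\Sp_{2g}(\Q)$.
\item For every $\ell\geq1$, the map $H_k(B_n[\ell];\Q)\to H_k(B_n[\gcd(\ell,32)];\Q)$ is an isomorphism.
\end{enumerate}
\end{corollary}

The second item is a hyperelliptic analogue of a theorem of Putman \cite{PutLevel}. For odd $\ell$ it is closely related to the stable homology of the Hurwitz spaces studied by Landesman--Levy \cite{LL} and Ma \cite{Ma}. We do not determine whether the group $\SI_g$ itself is finitely generated, and we do not expect the quadratic range or the exponent $32$ to be optimal.

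The closest earlier result is Gaifullin's theorem \cite{Gai} that the homology of the full Torelli group is finitely generated in a stable range. The plan of proving that transvections act unipotently, and then appealing to bounded generation, is his. In the full mapping class group, a transvection has many commuting lifts, namely the twists about disjoint homologous curves. These are missing in our setting, because disjoint arcs in $D_n$ never lift to homologous curves when $n\geq5$. So unipotence needs a different proof.

We obtain it by adapting two ideas from Br\"uck--Sroka's proof \cite{BrSr} of Gunnells' theorem, which builds on work of Putman \cite{PutInf}. The first is that a complex can stay highly connected when its vertices are confined to a hyperplane $W=x^\perp$. The second is to induct on the genus by splitting off hyperbolic pairs. We carry out both in the disc $D_n$. Confining the vertices to $W$ ensures that $t_x^2$ preserves every $\BI_n$-orbit of simplices, and the induction then reduces the problem to classes supported away from many hyperbolic pairs. The new ingredient is a proof of unipotence for such classes, which uses a vanishing result for the twisted homology of configuration spaces.

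\textbf{Outline.} Section \ref{sec:restricted} introduces the restricted disc complex and shows that it is highly connected. Section \ref{sec:frames} treats classes that are supported away from a large subdisc. Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:main} and its corollaries.

\section{The restricted disc complex}\label{sec:restricted}

This section describes how subdiscs decompose the lattice $V_n$, and studies the complex of subdiscs that are orthogonal to a given vector.

\begin{notation}
Homology has integer coefficients unless stated otherwise. An \emph{$m$-disc} is a closed disc $D$ in the interior of $D_n$ that contains exactly $m$ marked points, all in its interior. We write $P(D)\leq P_n$ for its pure braid group and $\Lambda(D)\subseteq\Lambda_n$ for the first homology of its preimage in $\Sigma_n$. If $m$ is odd, then $\Lambda(D)$ is unimodular of rank $m-1$. The deck transformation $\iota$ of $\Sigma_n$ acts on $\Lambda_n$ by $-1$. For even $n$, we have $\Lambda_n=b^\perp\subset V_n$, where $b$ is the class of a boundary component of $\Sigma_n$.
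\end{notation}

\begin{theorem}[Arnol'd, A'Campo \cite{AC}; see {\cite[Section 3]{BM}}]\label{thm:image}
The group $\BI_n$ is contained in $P_n$. The image $\Gamma_n=\rho(P_n)$ is the group of all elements of $\Sp(V_n)$ that are congruent to the identity modulo $2$ and, if $n$ is even, fix $b$.
\end{theorem}

In particular, $t_x^2\in\Gamma_n$ for all $x\in\Lambda_n$, and $\Gamma_n$ acts on $H_k(\BI_n)$ by conjugation.

\begin{lemma}\label{lem:split}
Let $m\geq 3$ be odd, let $D^0,\dots,D^p$ be disjoint $m$-discs, and assume that $n'=n-(p+1)(m-1)\geq3$. There is an orthogonal decomposition
\[
V_n\cong\Lambda(D^0)\oplus\dots\oplus\Lambda(D^p)\oplus V_{n'}
\]
with $\Lambda_n\cap V_{n'}=\Lambda_{n'}$. The stabilizer of the discs in $P_n$ decomposes as
\[
P(D^0)\times\dots\times P(D^p)\times P_{n'},
\]
where each factor acts by $\rho$ on its own summand and trivially on the others. The elements of $P_{n'}$ are represented by homeomorphisms that are the identity on every $D^i$. In particular, the stabilizer in $\BI_n$ is $(\BI_m)^{p+1}\times\BI_{n'}$.
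\end{lemma}

\begin{proof}
Collapse each $D^i$ to a marked point. This gives a surjection from the stabilizer to $P_{n'}$ with kernel $\prod_iP(D^i)$. On the covers, it gives an equivariant surjection $V_n\to V_{n'}$ with kernel $\bigoplus_i\Lambda(D^i)$, which identifies the orthogonal complement of this kernel with $V_{n'}$.

Cabling defines a section $c$ from $P_{n'}$ to the stabilizer, with values in braids that are the identity on each $D^i$. The lift of $c(\beta)$ restricts to the identity or to $\iota$ over $D^i$, so it acts on $\Lambda(D^i)$ by a sign. This sign is a homomorphism $P_{n'}\to\Z/2$. It lifts to a homomorphism $\epsilon_i\colon P_{n'}\to\Z$, because $H_1(P_{n'})$ is free abelian. The Dehn twist $T_i$ about $\partial D^i$ is central in the stabilizer, acts by $-1$ on $\Lambda(D^i)$ and acts trivially on $\Lambda(D^i)^\perp$. Hence $\beta\mapsto c(\beta)\prod_iT_i^{\epsilon_i(\beta)}$ is a section with the required properties.
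\end{proof}

\begin{definition}
For a compact connected surface $S$ with marked points, let $\cD_m(S)$ be the simplicial complex whose $p$-simplices are the isotopy classes of systems of $p+1$ disjoint $m$-discs in $S$. Given $x\in\Lambda_n$, set $W=x^\perp$. The \emph{restricted disc complex} $\cD_m(W)$ is the full subcomplex of $\cD_m(D_n)$ on the discs $D$ with $\Lambda(D)\subseteq W$.
\end{definition}

The main result of this section is the following.

\begin{theorem}\label{thm:conn}
If $m\geq3$ is odd, then $\cD_m(W)$ is $\bigl(\lfloor\frac{n+1}{4m-3}\rfloor-2\bigr)$-connected.
\end{theorem}

We deduce it from the unrestricted case and the lemma that follows.

\begin{theorem}[Skipper--Wu {\cite[Section 3]{SW}}]\label{thm:SW}
If $d\geq2$ and $S$ has $s$ marked points, then $\cD_d(S)$ is $\bigl(\lfloor\frac{s+1}{2d-1}\rfloor-2\bigr)$-connected.
\end{theorem}

\begin{lemma}\label{lem:abundance}
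If $m\geq3$ is odd, then every $(2m-1)$-disc $D'$ contains an $m$-disc $D$ with $\Lambda(D)\subseteq W$.
\end{lemma}

\begin{proof}
The orthogonal projection of $x$ to $\Lambda(D')$ is a multiple of a primitive vector $v$. We identify $\Lambda(D')/2$ in the usual way with the group of even subsets of the marked points of $D'$. Choose a simple closed curve $\gamma\subset D'$ that surrounds exactly the subset corresponding to $v$. A lift of $\gamma$ represents a primitive class that is congruent to $v$ modulo $2$.

The level $2$ subgroup of $\Sp(\Lambda(D'))$ acts transitively on the primitive vectors with a given reduction modulo $2$. By Theorem \ref{thm:image}, we may therefore move $\gamma$ by an element of $P(D')$ so that a lift represents $v$. One of the two components of $D'\setminus\gamma$ has at least $m$ marked points, and any $m$-disc in this component is as required.
\end{proof}

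\begin{proof}[Proof of Theorem \ref{thm:conn}]
We use a retraction argument of Putman \cite{PutPartial}. Set $d=2m-1$ and $c=\lfloor\frac{n+1}{2d-1}\rfloor-2$. Let $X$ be the complex of systems of disjoint discs, each of which is either a $d$-disc or a vertex of $\cD_m(W)$. By Theorem \ref{thm:SW}, its subcomplex $\cD_d(D_n)$ is $c$-connected.

Call a simplex of $X$ bad if it lies in $\cD_m(W)$. This is a set of bad simplices for the pair $(X,\cD_d(D_n))$ in the sense of \cite[\S2.1]{HV}. The good link of a bad $p$-simplex is $\cD_d(S)$, where $S$ is the complement of its discs. The surface $S$ has $n-(p+1)m$ marked points and $m\leq2d-1$, so the good link is $(c-p-1)$-connected. By \cite[Corollary 2.2]{HV}, $X$ is $c$-connected.

Using Lemma \ref{lem:abundance}, choose a vertex of $\cD_m(W)$ inside each $d$-disc. Disjoint discs have disjoint subdiscs, so these choices define a simplicial retraction $X\to\cD_m(W)$. Hence $\cD_m(W)$ is $c$-connected.
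\end{proof}

\section{Isotropic frames and configuration spaces}\label{sec:frames}

Let $\gamma$ be an automorphism of an abelian group $M$. We call $z\in M$ \emph{$\gamma$-unipotent} if $(\gamma-1)^ez=0$ for some $e\geq1$, and we call $M$ \emph{locally $\gamma$-unipotent} if all of its elements are. The latter property passes to subquotients, extensions and direct sums. The main result of this section is the following theorem.

\begin{theorem}\label{thm:local}
Let $k\geq1$, let $r=2k+1$ and let $D\subset D_n$ be a $(2r+1)$-disc. Let $J\leq\BI_n$ be a subgroup whose elements are represented by homeomorphisms that are the identity on $D$, and let $z\in H_k(\BI_n)$ lie in the image of $H_k(J)$. Then $z$ is $t_x^{32}$-unipotent for every $x\in\Lambda_n\cap\Lambda(D)^\perp$.
\end{theorem}

We keep this notation throughout the section, and set $V'=\Lambda(D)^\perp$ and $\Lambda'=\Lambda_n\cap V'$. Since $P(D)$ centralizes $J$, Theorem \ref{thm:image} shows:
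\begin{equation}\label{eq:fixed}
\text{$z$ is fixed by the level $2$ subgroup of $\Sp(\Lambda(D))$.}
\end{equation}

Choose disjoint $2$-discs $\Delta_1,\dots,\Delta_r\subset D$. The preimage of $\Delta_i$ is an annulus, and we write $y_i$ for the class of its core. The $y_i$ form an isotropic frame: they are a basis of a Lagrangian summand $Y\subset\Lambda(D)$. We have $Y^\perp=Y\oplus V'$.

If $\gamma\in\Sp(V_n)$ acts trivially on $Y$ and on $Y^\perp/Y$, then there are unique $h_i\in V'$ such that $\gamma v=v+\sum_i\omega(h_i,v)y_i$ for all $v\in Y^\perp$. The assignment $\mu(\gamma)=\sum_ih_i\otimes y_i$ is a homomorphism. Its kernel is central in the group of such $\gamma$ and is contained in $\Sp(\Lambda(D))$. We define
\[
L=2\Lambda'\otimes Y,\qquad \widehat N=\Gamma_n\cap\mu^{-1}(L).
\]
For a field $\K$, a character $\chi\colon L\to\K^\times$ and $y\in Y$, let $\chi_y$ be the character $h\mapsto\chi(2h\otimes y)$ of $\Lambda'$. We call $\chi$ \emph{generic} if $\chi_{y_i}\neq1$ for all $i$.

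\subsection{Pushing the frame}

Let $G\leq P_n$ be the stabilizer of the discs $\Delta_i$. Forgetting the $2r$ marked points in these discs gives a homomorphism $G\to P_{n-2r}$. Its kernel is the framed pure braid group $\Z^r\times\pi_1\operatorname{Conf}_r(S)$. Here $S$ is the interior of $D_n$ with the other $n-2r$ marked points removed, $\operatorname{Conf}_r$ is the ordered configuration space, and $\Z^r$ is generated by the twists about the curves $\partial\Delta_i$.

Let $\widetilde S\to S$ be the restriction of the cover $\Sigma_{n-2r}\to D_{n-2r}$. Let $F$ be the subgroup of the kernel in which every $\Delta_i$ travels along a loop that lifts to a loop in $\widetilde S$. Then $F\cong\Z^r\times\pi_1(X_r)$, where
\[
X_r=\{(u_1,\dots,u_r)\in\widetilde S^r: u_i\neq u_j\text{ and }u_i\neq\iota u_j\text{ for }i\neq j\}.
\]
The space $X_r$ is a finite cover of $\operatorname{Conf}_r(S)$. So it is aspherical, and $F$ is of type $FP_\infty$.

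\begin{lemma}\label{lem:push}
The subgroup $F$ is normal in $G$, and $N=\rho(F)$ is contained in $\widehat N$. There is an identification $\Lambda'\cong\Lambda_{n-2r}$ with the following property. If $f\in F$ moves $u_i$ along a loop with class $h_i\in\Lambda_{n-2r}$, then $\mu(\rho(f))=2\sum_ih_i\otimes y_i$ for suitable orientations of the $y_i$. In particular, $\mu(N)=L$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the cover with first homology $V_n$, and let $\Sigma'$ be the complement of the $r$ annuli in $\Sigma$. The image of $H_1(\Sigma')$ in $V_n$ is $Y^\perp$. Capping the $2r$ new boundary circles gives a $G$-equivariant isomorphism $Y^\perp/Y\cong V_{n-2r}$, which takes $\Lambda'$ to $\Lambda_{n-2r}$.

The two boundary circles over $\partial\Delta_i$ have classes $y_i$ and $-y_i$. An element of the kernel of $G\to P_{n-2r}$ exchanges them exactly when the loop of $\Delta_i$ does not lift. So $F$ is the subgroup of this kernel that acts trivially on $Y$, and it is normal in $G$.

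Pushing a boundary circle $\partial$ of $\Sigma'$ along a loop with class $h$ changes $v\in H_1(\Sigma')$ by $\omega(h,v)[\partial]$, up to a global sign convention. The lift of $f$ pushes the two circles over $\partial\Delta_i$ along loops with classes $h_i$ and $\iota h_i=-h_i$. Their contributions add up to $2\omega(h_i,v)y_i$. Finally, all tuples $(h_1,\dots,h_r)$ occur, since $\pi_1(X_r)\to H_1(\widetilde S)^r\to\Lambda_{n-2r}^r$ is surjective.
\end{proof}

\begin{lemma}\label{lem:vanish}
If $\chi$ is generic, then $H_q(F;\K_\chi)=0$ for $q\leq k$, where $F$ acts on $\K_\chi$ through $\chi\circ\mu\circ\rho$.
\end{lemma}

\begin{proof}
The factor $\Z^r$ acts trivially, so it suffices to consider $X_r$. We prove a more general statement by deletion and restriction. Let $\psi_1,\dots,\psi_s$ be characters of $\Lambda_{n-2r}$, at least $a$ of which are nontrivial, and let $\psi=\psi_1\boxtimes\dots\boxtimes\psi_s$ be the resulting local system on $\widetilde S^s$. Let $\cA$ be any set of hypersurfaces of the form $\{u_i=u_j\}$ or $\{u_i=\iota u_j\}$ with $i\neq j$, and let $X_\cA$ be the complement of their union. We claim that
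\[
H_q(X_\cA;\psi)=0\quad\text{for }2q<a.
\]

We use induction on $s$ and then on $|\cA|$. If $\cA$ is empty, the claim follows from the K\"unneth formula, because $H_0(\widetilde S;\psi_i)=0$ for $\psi_i\neq1$. Otherwise, choose $Z\in\cA$ and set $\cA'=\cA\setminus\{Z\}$. Under the identification $Z\cong\widetilde S^{s-1}$, each member of $\cA'$ meets $Z$ in the empty set or in a hypersurface of the same form. So $Z\cap X_{\cA'}=X_{\cA''}$ for some $\cA''$. The restriction of $\psi$ to $Z$ is obtained by replacing $\psi_i$ and $\psi_j$ by $\psi_i\psi_j^{\pm1}$, so at least $a-2$ of its factors are nontrivial.

As $X_{\cA''}\subset X_{\cA'}$ is a closed cooriented submanifold of codimension $2$ with complement $X_\cA$, there is an exact Gysin sequence
\[
H_{q-1}(X_{\cA''};\psi)\to H_q(X_\cA;\psi)\to H_q(X_{\cA'};\psi).
\]
The outer terms vanish for $2q<a$ by induction, which proves the claim. By Lemma \ref{lem:push}, the lemma is the case $s=a=r=2k+1$.
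\end{proof}

\subsection{From vanishing to torsion}

Set $U=N\cap\ker\mu$. This is a central subgroup of $N$ with quotient $L$. So $N$ is a finitely generated nilpotent group, and the ring $R=\Z[N]$ is Noetherian.

Extend a character $\chi$ of $L$ to ring homomorphisms $R\to\Z[L]\to\K$. We call an $R$-module \emph{$\chi$-torsion} if each of its elements is annihilated by some $\lambda\in R$ with $\chi(\lambda)\neq0$. The set of such $\lambda$ is closed under multiplication. Hence the class of $\chi$-torsion modules is closed under subquotients, extensions and direct sums. Let $\Pi=F\cap\BI_n$ be the kernel of $F\to N$.

\begin{lemma}\label{lem:torsion}
If $\chi$ is generic, then $H_q(\Pi)$ is $\chi$-torsion for $q\leq k$.
\end{lemma}

\begin{proof}
As $F$ is of type $FP_\infty$, there is a complex $C_*$ of finitely generated free $R$-modules with homology $H_*(\Pi)$. The complex $\K\otimes_RC_*$ computes $H_*(F;\K_{\chi^{-1}})$. Since $\chi^{-1}$ is generic, it is exact in degrees at most $k$ by Lemma \ref{lem:vanish}. Let $\mathfrak p\subset\Z[L]$ be the kernel of $\chi$. By Nakayama's lemma, $\Z[L]_{\mathfrak p}\otimes_RC_*$ is also exact in degrees at most $k$. There is a spectral sequence
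\[
E^2_{i,j}=H_i(U;H_j(\Pi))_{\mathfrak p}\Longrightarrow H_{i+j}(\Z[L]_{\mathfrak p}\otimes_RC_*).
\]

Let $q\leq k$ and assume by induction that $H_j(\Pi)$ is $\chi$-torsion for $j<q$. Because $U$ is central, the $R$-module $H_i(U;H_j(\Pi))$ is a subquotient of a direct sum of copies of $H_j(\Pi)$. So $E^2_{i,j}=0$ for $j<q$, and hence $E^2_{0,q}=0$.

Write $M=H_q(\Pi)$ and $I=\ker(R\to\Z[L])$. We have shown that $(M/IM)_{\mathfrak p}=0$. As $M$ is finitely generated over $R$, there is $\lambda\in R$ with $\chi(\lambda)\neq0$ and $\lambda M\subseteq IM$. The ideal $I$ is generated by finitely many central elements. It follows that $\lambda^eM\subseteq I^eM$ for all $e$. It also follows that the Rees ring of $I$ is Noetherian, so the Artin--Rees lemma holds for $I$. Given $w\in M$, we thus have
\[
\lambda^ew\in I^eM\cap Rw\subseteq Iw
\]
for large $e$. So $(\lambda^e-\nu)w=0$ for some $\nu\in I$, and $\chi(\lambda^e-\nu)=\chi(\lambda)^e\neq0$.
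\end{proof}

For $x,w\in V_n$ with $\omega(x,w)=0$, we write
\[
E(x,w)=t_{x+w}t_x^{-1}t_w^{-1}\colon v\mapsto v+\omega(x,v)w+\omega(w,v)x.
\]
If $w'$ is also orthogonal to $x$, a direct calculation gives
\begin{equation}\label{eq:heis}
E(x,w)E(x,w')=E(x,w+w')\,t_x^{\omega(w,w')}.
\end{equation}

The next step plays a vanishing result against an arithmetic symmetry, an idea that appears in work of Dimca--Papadima \cite{DP}.

\begin{proposition}\label{prop:eichler}
For all $x\in\Lambda'$ and $y\in Y$, the class $z$ is $E(x,4y)$-unipotent.
\end{proposition}

\begin{proof}
By \eqref{eq:fixed}, the central subgroup $\widehat N\cap\ker\mu$ of $\widehat N$ fixes $z$. So the $\widehat N$-submodule of $H_k(\BI_n)$ generated by $z$ is a cyclic $\Z[L]$-module $\Z[L]/\mathfrak a$. We make two observations about the ideal $\mathfrak a$.

\emph{No generic character vanishes on $\mathfrak a$.} Let $\chi$ be generic and set $K=G\cap\BI_n$. The subgroups $F$ and $K$ are normal in $G$ and intersect in $\Pi$, so $FK/\Pi=N\times K/\Pi$. Therefore
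\[
E^2_{p,q}=H_p(K/\Pi;H_q(\Pi))\Longrightarrow H_{p+q}(K)
\]
is a spectral sequence of $R$-modules, with $R$ acting on $E^2$ through the coefficients. By Lemma \ref{lem:torsion}, $E^2_{p,q}$ is $\chi$-torsion for $q\leq k$. Hence so is $H_k(K)$. The map $H_k(K)\to H_k(\BI_n)$ is $R$-linear, and its image contains $z$ because $J\leq K$. So $\mathfrak a$ contains an element on which $\chi$ is nonzero.

\emph{The ideal $\mathfrak a$ is invariant under the level $2$ subgroup of $\GL(Y)$.} An element $\alpha$ of this subgroup extends to an element of the level $2$ subgroup of $\Sp(\Lambda(D))$: let it act on a Lagrangian complement of $Y$ by the inverse transpose. This extension fixes $z$ by \eqref{eq:fixed}, normalizes $\widehat N$, and acts on $L$ by $1\otimes\alpha$.

Now let $\mathfrak p\supseteq\mathfrak a$ be a prime ideal and let $\chi$ be the tautological character of $L$ with values in the fraction field of $\Z[L]/\mathfrak p$. Suppose that $\chi^2\neq1$. After renumbering, $\chi_{y_1}^2\neq1$. Define $\alpha\in\GL(Y)$ by
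\[
\alpha(y_i)=\begin{cases}y_i&\text{if }\chi_{y_i}\neq1,\\ y_i+2y_1&\text{if }\chi_{y_i}=1.\end{cases}
\]
Then $\chi\circ(1\otimes\alpha)$ is generic, and it vanishes on $\mathfrak a$ by the second observation. This contradicts the first observation, so $\chi^2=1$.

It follows that for each $l\in L$, written multiplicatively, $l^2-1$ lies in every prime ideal containing $\mathfrak a$. So some power of $l^2-1$ annihilates $z$. Apply this to $l=\mu(E(x,2y))=2x\otimes y$ and use that $E(x,2y)^2=E(x,4y)$.
\end{proof}

\subsection{Hyperbolic pairs}

To pass from the elements $E(x,4y)$ to the transvection $t_x$, we use the Heisenberg group associated with a hyperbolic pair.

\begin{lemma}\label{lem:heis}
Let $A,B,C$ be automorphisms of an abelian group such that $AB=CBA$ and $C$ commutes with $A$ and $B$. If an element $w$ is $A$-unipotent and $B$-unipotent, then it is $C$-unipotent.
\end{lemma}

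\begin{proof}
Choose $e$ with $(A-1)^ew=(B-1)^ew=0$. The relation $A^iB=C^iBA^i$ gives
\begin{equation}\label{eq:eigen}
(C^iB-1)^eA^iw=0\quad\text{for all }i\in\Z.
\end{equation}
Let $M$ be the span of the orbit of $w$ under $\langle A,B,C\rangle$. As a $\Z[C^{\pm1}]$-module, $M$ is generated by the finitely many elements $B^jA^iw$ with $0\leq i,j<e$. It suffices to show that $C-1$ lies in every prime ideal $\mathfrak p$ of $\Z[C^{\pm1}]$ that contains the annihilator of $M$.

Let $\kappa$ be the residue field at $\mathfrak p$ and let $q\in\kappa$ be the image of $C$. The vector space $M\otimes_{\Z[C^{\pm1}]}\kappa$ is nonzero by Nakayama's lemma, so the image $\bar w$ of $w$ in it is nonzero. Consider the proper ideal $\mathfrak b=\{f\in\kappa[T]:f(A)\bar w=0\}$.

By \eqref{eq:eigen}, $A^i\bar w$ lies in the generalized eigenspace of $B$ with eigenvalue $q^{-i}$. So if $\sum_ic_iT^i\in\mathfrak b$ and $a\in\kappa$, then the partial sum over those $i$ with $q^i=a$ also lies in $\mathfrak b$. Hence $\mathfrak b$ is invariant under the substitution $T\mapsto qT$. It therefore contains both $(T-1)^e$ and $(qT-1)^e$, which forces $q=1$.
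\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Number the marked points of $D$ as $1,\dots,2r+1$ along an embedded arc. Apply Proposition \ref{prop:eichler} first to the $2$-discs around $\{1,2\},\{3,4\},\dots,\{2r-1,2r\}$, and then to those around $\{2,3\},\{4,5\},\dots,\{2r,2r+1\}$. Let $y$ and $y'$ be the classes of the discs around $\{1,2\}$ and $\{2,3\}$, oriented so that $\omega(y,y')=1$. Then $z$ is unipotent for both $A=E(x,4y)$ and $B=E(x,4y')$. By \eqref{eq:heis}, we have $AB=t_x^{32}BA$, and $t_x$ commutes with $A$ and $B$. The theorem follows from Lemma \ref{lem:heis}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Theorem \ref{thm:main} is an immediate consequence of the following two propositions.

\begin{proposition}\label{prop:unip}
Assume that $k=0$, or that $n\geq16(k+1)^2$, or that $k=1$ and $n\geq18$. Then $H_k(\BI_n)$ is locally $t_x^{32}$-unipotent for every $x\in\Lambda_n$.
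\end{proposition}

\begin{proposition}\label{prop:fg}
Let $n\geq5$. If $H_j(\BI_n)$ is locally $t_x^{32}$-unipotent for all $j\leq k$ and all $x\in\Lambda_n$, then $H_k(\BI_n)$ is a finitely generated abelian group.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:unip}}

Write $\tau=t_x^{32}$ and $W=x^\perp$. The case $k=0$ is trivial.

Suppose that $k=1$ and $n\geq18$. By \cite{BMP}, the group $\BI_n$ is generated by squares of Dehn twists about curves that surround $3$ or $5$ marked points. Outside such a curve there is a $13$-disc. By Lemma \ref{lem:abundance}, it contains a $7$-disc $D$ with $\Lambda(D)\subseteq W$. Theorem \ref{thm:local} shows that the class of the generator in $H_1(\BI_n)$ is $\tau$-unipotent, which settles this case.

For the general case, we use induction on $k$. Let $k\geq 1$ and $n\geq16(k+1)^2$, and set $m=4k+3$ and $X=\cD_m(W)$. Since $n+1\geq(k+1)(4m-3)$, Theorem \ref{thm:conn} shows that $X$ is $(k-1)$-connected. Hence the equivariant homology $H_k^{\BI_n}(X)$ surjects onto $H_k(\BI_n)$.

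The preimage of $\langle\tau\rangle$ in $P_n$ fixes $x$, so it acts on $X$. It acts without permuting the vertices of any simplex, because it consists of pure braids. We obtain a $\tau$-equivariant spectral sequence
\[
E^1_{p,q}=H_q(\BI_n;C_p(X))=\bigoplus_{\sigma}H_q((\BI_n)_\sigma)\Longrightarrow H^{\BI_n}_{p+q}(X),
\]
where $\sigma$ runs through representatives for the $\BI_n$-orbits of $p$-simplices.

Let $\sigma$ be a $p$-simplex with $p\leq k$, and set $n_p=n-(p+1)(4k+2)$. Lemma \ref{lem:split} gives
\[
(\BI_n)_\sigma=(\BI_m)^{p+1}\times\BI_{n_p}.
\]
All discs of $\sigma$ are orthogonal to $x$, so $x\in\Lambda_{n_p}$. By Theorem \ref{thm:image}, $\tau$ has a lift in the factor $P_{n_p}$ of the stabilizer of $\sigma$ in $P_n$. Thus $\tau$ preserves the summand indexed by $\sigma$. It acts on this summand through an automorphism of $(\BI_n)_\sigma$ that is the identity on $(\BI_m)^{p+1}$ and induces the action of $t_x^{32}\in\Gamma_{n_p}$ on $H_*(\BI_{n_p})$.

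If $1\leq p\leq k$, then
\[
16(k+1)^2-16(k+1-p)^2\geq16p(k+2)\geq(p+1)(4k+2),
\]
so $n_p\geq16(k+1-p)^2$. By induction, $H_j(\BI_{n_p})$ is locally $\tau$-unipotent for $j\leq k-p$. The K\"unneth theorem then shows that $E^1_{p,k-p}$ is locally $\tau$-unipotent. So the quotient of $H_k(\BI_n)$ by the image of $E^1_{0,k}$ is locally $\tau$-unipotent.

It remains to consider the image of $H_k(\BI_m\times\BI_{n_0})$ for each vertex $D$ of $X$. As $n_0\geq16k^2$, the groups $H_j(\BI_{n_0})$ with $j<k$ are locally $\tau$-unipotent by induction. By the K\"unneth theorem, so is the cokernel of
\[
H_k(\BI_{n_0})\to H_k(\BI_m\times\BI_{n_0}).
\]
Finally, the elements of $\BI_{n_0}$ are the identity on $D$, the disc $D$ has $2(2k+1)+1$ marked points, and $x$ is orthogonal to $\Lambda(D)$. So the image of $H_k(\BI_{n_0})$ in $H_k(\BI_n)$ is locally $\tau$-unipotent by Theorem \ref{thm:local}. This completes the induction. \qed

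\subsection{Proof of Proposition \ref{prop:fg}}

This step follows Gaifullin's strategy \cite{Gai}. By induction on $k$, we may assume that $H_j(\BI_n)$ is a finitely generated abelian group for $j<k$.

We first show that $H_k(\BI_n)$ is a finitely generated $\Z[\Gamma_n]$-module. The arithmetic group $\Gamma_n$ is of type $FP_\infty$ \cite{BS}. So every $\Gamma_n$-module that is finitely generated over $\Z$ is of type $FP_\infty$ over $\Z[\Gamma_n]$. Since $P_n$ has a finite classifying space, $H_*(\BI_n)$ is the homology of a complex $C_*$ of finitely generated free $\Z[\Gamma_n]$-modules. Let $\mathcal Z_j$ and $\mathcal B_j$ be its cycles and boundaries. Starting from $\mathcal Z_0=C_0$, the exact sequences
\[
0\to\mathcal B_j\to\mathcal Z_j\to H_j(\BI_n)\to0,\qquad 0\to\mathcal Z_{j+1}\to C_{j+1}\to\mathcal B_j\to0
\]
show successively that $\mathcal Z_0,\dots,\mathcal Z_k$ are of type $FP_\infty$. So $H_k(\BI_n)$ is finitely generated over $\Z[\Gamma_n]$.

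It now suffices to show that the $\Gamma_n$-orbit of any class spans a finitely generated abelian group. Let $\overline\Gamma_n$ be $\Sp(V_n)$ if $n$ is odd, and the stabilizer of $b$ in $\Sp(V_n)$ if $n$ is even. We claim that there are $x_1,\dots,x_s\in\Lambda_n$ with
\[
\overline\Gamma_n=\langle t_{x_1}\rangle\langle t_{x_2}\rangle\cdots\langle t_{x_s}\rangle.
\]
By Tavgen's theorem \cite{Tav}, $\Sp_{2g}(\Z)$ is a product of finitely many root subgroups for $g\geq2$. Each root subgroup is generated by a transvection or by an element $E(x,w)$, which is a product of three commuting transvections and their inverses. This proves the claim for odd $n$. For even $n$, the group $\overline\Gamma_n$ is the semidirect product of $\Sp(b^\perp/b)$ and a Heisenberg group. The latter is a product of $\langle t_b\rangle$ and finitely many groups $\langle E(x,b)\rangle$ with $x\in\Lambda_n$, so the claim holds in this case too.

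Write $\gamma\in\Gamma_n$ as $\prod_it_{x_i}^{32a_i+c_i}$ with $0\leq c_i<32$, and move the factors $t_{x_i}^{c_i}$ to the right. This gives
\[
\gamma=t_{x_1'}^{32a_1}\cdots t_{x_s'}^{32a_s}\gamma_0,
\]
where $x_i'\in\Lambda_n$ and $\gamma_0\in\Gamma_n$ depend only on $(c_1,\dots,c_s)$. By local unipotence, the translates of a finitely generated subgroup of $H_k(\BI_n)$ under $\langle t_{x_i'}^{32}\rangle$ span a finitely generated subgroup. Applying this $s$ times for each of the finitely many tuples $(c_1,\dots,c_s)$ finishes the proof. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
The central extension \eqref{eq:central} gives an exact Gysin sequence
\[
H_k(\BI_{2g+1})\to H_k(\SI_g)\to H_{k-2}(\SI_g).
\]
The claim follows from Theorem \ref{thm:main} by induction on $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:level}]
Write $\Sp=\Sp_{2g}(\Z)$ and $Q=\rho(B_n)$. For $q\leq k$, let $\phi$ be the representation of $Q$ on $H_q(\BI_n;\Q)$. It is finite-dimensional by Theorem \ref{thm:main}.

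By Bass--Milnor--Serre \cite[Section 16]{BMS}, $\phi$ agrees with an algebraic representation $\phi_0$ on a normal subgroup of finite index. This subgroup is Zariski dense, so each $\theta(\gamma)=\phi_0(\gamma)^{-1}\phi(\gamma)$ commutes with the image of $\phi_0$. Hence $\theta$ is a homomorphism with finite image. The element $\theta(t_x^{32})$ has finite order and is a product of two commuting unipotent elements, so it is trivial. The elements $t_x^{32}$ generate $\Sp[32]$ by \cite{BMS}. So $\theta$ factors through $Q/\Sp[32]$, which proves the first item.

Consequently, $H_q(\BI_n;\Q)$ is a direct sum of representations $M\otimes M'$, with $M$ algebraic and $M'$ a representation of $Q/\Sp[32]$. By Borel's stability theorem \cite{Bor}, with the range given in \cite{Tsh}, the map $H_p(\Gamma;M)\to H_p(\Sp;M)$ is an isomorphism for $p\leq g-2$ and every subgroup $\Gamma\leq\Sp$ of finite index. Set $Q[\ell]=Q\cap\Sp[\ell]$. Passing through the normal subgroup $\Sp[32\ell]$ gives natural isomorphisms
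\[
H_p(Q[\ell];M\otimes M')\cong H_p(\Sp;M)\otimes M'_{Q[\ell]}\qquad(p\leq g-2).
\]
Let $\ell'=\gcd(\ell,32)$. As $\Sp[\ell]\Sp[32]=\Sp[\ell']$, the groups $Q[\ell]$ and $Q[\ell']$ have the same image in $Q/\Sp[32]$. So the inclusion $B_n[\ell]\leq B_n[\ell']$ induces isomorphisms
\[
H_p(Q[\ell];H_q(\BI_n;\Q))\cong H_p(Q[\ell'];H_q(\BI_n;\Q))
\]
for $q\leq k$ and $p\leq k+1$. Comparing the two Hochschild--Serre spectral sequences proves the second item.
\end{proof}

\end{document}
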